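\documentclass{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\oo}{\mathcal O}
\newcommand{\db}{\bar\partial}
\newcommand{\sbar}{\bar\sigma}

\title{Hyper-K\"ahler submanifolds of irreducible symplectic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A subvariety of a hyper-K\"ahler manifold is trianalytic if it is complex for all three complex structures. The basic examples are fixed loci of symplectic automorphisms of finite order. We show that fourfolds of $K3^{[2]}$-type and of Kummer type contain no other smooth examples, for any hyper-K\"ahler metric: every smooth trianalytic surface is fixed by an automorphism of order $2$ or $3$, and there are five types. Moreover, for $K3^{[2]}$-type we bound the volume of all trianalytic surfaces, singular or not, and we prove that they exist only if the Picard number is at least $8$.
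\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a compact irreducible hyper-K\"ahler manifold with complex structures $I,J,K$. A closed subset of $X$ is \emph{trianalytic} if it is complex analytic for each of them \cite{V1}. The smooth trianalytic subvarieties are the hyper-K\"ahler submanifolds of $X$; they are totally geodesic. If an automorphism preserves the metric and $I,J,K$, the components of its fixed locus are such submanifolds.

The problem of finding all trianalytic subvarieties goes back to Verbitsky, who proved that the Hilbert scheme of points on a very general $K3$ surface has no non-trivial ones \cite{V2}. Kaledin and Verbitsky observed that generalized Kummer varieties always contain some, fixed by involutions \cite{KV}. Further restrictions were found in \cite{SV,Ku} for absolutely trianalytic subvarieties, i.e.~those which survive in every deformation of $X$. All these results concern generic hyper-K\"ahler structures. For special ones many fixed loci have been described \cite{C,Mo,Kaw,KMO}, but to our knowledge it was not known, even in dimension four, whether other hyper-K\"ahler submanifolds exist.

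We solve this problem for the two known deformation types of fourfolds, with no assumption on the complex structure or on the metric.

\begin{thm}\label{main}
Let $X$ be a fourfold of $K3^{[2]}$-type or of Kummer type, with any hyper-K\"ahler metric. Every connected smooth trianalytic surface in $X$ is a component of the fixed locus of a symplectic automorphism of order $2$ or $3$.
\end{thm}

Exactly five types of surfaces occur, see Theorem \ref{thm:class}. We do not classify singular trianalytic surfaces, but for $K3^{[2]}$-type we can bound them. Let $q$ be the Beauville--Bogomolov form and $\omega$ the K\"ahler class.

\begin{thm}\label{main2}
Let $F$ be an irreducible trianalytic surface, possibly singular, in a fourfold $X$ of $K3^{[2]}$-type. Then $2q(\omega)\le\int_F\omega^2\le 46\,q(\omega)$, and the Picard number of $X$ is at least $8$. If it is at most $13$, then $F$ is the $K3$ surface fixed by a symplectic involution.
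\end{thm}

The bound $8$ is sharp, so this is the optimal form of Verbitsky's theorem in dimension four.

The proofs go as follows. Restriction to $F$ defines an endomorphism $A$ of $H^2(X,\Q)$, whose largest eigenvalue $\lambda$ is the normalized volume of $F$. We find two equations for $\lambda$. The first is linear: on a fourfold of $K3^{[2]}$-type one component of the square of the Atiyah class vanishes, and this forces the normal bundle of $F$ to have second Chern number $6\lambda$. The second is quadratic and holds on every fourfold: $F$ defines a class in $H^2(X,\oo_X)$, and we compute its restriction to $F$ both globally and locally. For smooth $F$ we deduce that $A/\lambda$ is a projector. We then identify its kernel as a lattice and produce the automorphism by the Torelli theorem. The curvature calculus we use is that of Rozansky--Witten, Kapranov and Hitchin--Sawon \cite{RW,Kap,HS}, and the local computation is modelled on the proof of the holomorphic Lefschetz formula by the Bochner--Martinelli kernel \cite[Chapter 3]{GH}.

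Section \ref{sec:prelim} collects the known results we need, and Section \ref{sec:results} contains the precise statements. In Section \ref{sec:curv} we prove the two equations. We apply them to $K3^{[2]}$-type in Section \ref{sec:K3} and to Kummer type in Section \ref{sec:Kum}. In Section \ref{sec:related} we give two consequences, for $K3$ surfaces and for non-projective fourfolds.

\section{Preliminaries}\label{sec:prelim}

In this section we fix the notation and state the results that we quote.

\subsection{Lattices}
For an even lattice $L$ we write $D_L=L^\vee/L$ for the discriminant group with its quadratic form. Root lattices are positive definite. We use the following facts.
\begin{enumerate}
\item[(L1)] The signature of $L$ modulo $8$ is determined by $D_L$, and $\dim_{\mathbb F_2}D_L/2D_L\equiv\rk L \bmod 2$. If $M\subset L$ is primitive and non-degenerate, an isometry of $M$ which is trivial on $D_M$ extends to $L$ by the identity on $M^\perp$ \cite{Ni}.
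\item[(L2)] An even positive definite lattice of rank $18$ whose discriminant group is generated by $5$ elements embeds primitively in an even positive definite unimodular lattice of rank $24$ \cite[Corollary 1.12.3]{Ni}.
\item[(L3)] The set $\Delta$ of roots of such a unimodular lattice satisfies Venkov's identity $\sum_{r\in\Delta}(r,x)^2=\frac1{12}|\Delta|(x,x)$. If $\Delta$ is empty, the lattice is the Leech lattice \cite[Chapter 18]{CS}.
\item[(L4)] The sublattices of the Leech lattice isometric to $E_6^\vee(3)$, i.e.~the $\mathcal S$-lattices of type $2^{27}3^{36}$, form one orbit under its isometry group \cite{Cu}.
\end{enumerate}

\subsection{Hyper-K\"ahler fourfolds and their automorphisms}\label{subsec:X}
Let $X$ be a compact irreducible hyper-K\"ahler fourfold with a fixed metric. We regard it as a complex manifold by means of $I$, with symplectic form $\sigma$. Put $\Lambda=(H^2(X,\Z),q)$, and let $P\subset\Lambda_\R$ be the positive $3$-space spanned by $\omega_I,\omega_J,\omega_K$. There are constants $c_X$ and $C_X$ such that
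\[
\int_X\alpha^4=3c_Xq(\alpha)^2,\qquad \int_Xc_2(X)\alpha^2=C_Xq(\alpha).
\]
For the known types they are as follows, and in both cases $c_2(X)\in\Sym^2\Lambda_\Q$ (see \cite{BS,HT}).
\[
\begin{array}{c|c|c|c|c}
X&\Lambda&b_2&c_X&C_X\\\hline
K3^{[2]}\text{-type}&U^{\oplus3}\oplus E_8(-1)^{\oplus2}\oplus\langle-2\rangle&23&1&30\\
\text{Kummer type}&U^{\oplus3}\oplus\langle-6\rangle&7&3&54
\end{array}
\]
From now on automorphisms act trivially on $P$, so they preserve the metric and $I,J,K$. The Torelli theorem and the description of the monodromy groups give the following, see \cite{Ma} and \cite[Section 1]{MTW}.

\begin{thm}\label{torelli}
Let $g\in O(\Lambda)$ be the identity on $P$. If $X$ is of $K3^{[2]}$-type, $g$ is induced by a unique automorphism. If $X$ is of Kummer type, $\det g=1$ and $g$ is trivial on $D_\Lambda$, then $g$ is induced by an automorphism.
\end{thm}

If $X$ is of $K3^{[2]}$-type, then $H^4(X,\Q)=\Sym^2\Lambda_\Q$ and $\int c_2(X)^2=828$. A symplectic involution fixes a $K3$ surface and $28$ points, and its anti-invariant lattice is $E_8(-2)$ \cite{Mo}. We also need the example of Namikawa and Kawatani \cite{Na,Kaw}. On the variety of lines of a smooth cubic $f_1(x_0,x_1,x_2)+f_2(x_3,x_4,x_5)=0$, multiplying $x_3,x_4,x_5$ by $e^{2\pi i/3}$ gives a symplectic automorphism which fixes an abelian surface. Its coinvariant lattice has rank $18$, as one reads off from the Jacobian ring.

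If $X$ is of Kummer type, then $h^{1,1}=h^{1,3}=5$ and $h^{1,2}=4$. We use the following results of \cite{BNS,HT}, see also \cite{KM}. The automorphisms acting trivially on $\Lambda$ form a group $G_0\rtimes\Z/2\Z$ with $G_0\simeq(\Z/3\Z)^4$, and the non-trivial elements of $G_0$ have finitely many fixed points. The $81$ involutions $\iota_\tau$ of this group are indexed by an affine space $\mathbb A$ over $G_0$, on which $\iota_\tau$ acts as the reflection in the point $\tau$. Each $\iota_\tau$ fixes a $K3$ surface $Z_\tau$ and $36$ isolated points, and
\begin{equation}\label{eq:Z}
Z_\tau^2=4,\qquad Z_\tau\cdot Z_{\tau'}=1\quad(\tau\ne\tau'),\qquad \sum_\tau[Z_\tau]=3c_2(X).
\end{equation}
The differences $[Z_\tau]-[Z_{\tau'}]$ span the orthogonal complement $\Pi$ of $\Sym^2\Lambda_\Q$ in $H^4(X,\Q)$. For $K3^{[2]}$-type we put $\Pi=0$.

\subsection{Trianalytic surfaces}
The normalization of an irreducible trianalytic subvariety is a hyper-K\"ahler manifold, and it maps to $X$ by a totally geodesic immersion, holomorphic for $I,J,K$ \cite{V3}. By a \emph{trianalytic surface} we mean such a normalization $f\colon F\to X$ with $\dim F=2$, and we call it \emph{smooth} if $f$ is an embedding. Thus $F$ is a $K3$ surface or a torus. Let $N$ be the normal bundle and put
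\[
e=\int_Fc_2(F)\in\{24,0\},\qquad k=\int_Fc_2(N).
\]
Define a self-adjoint endomorphism $A$ of $\Lambda_\Q$ and a number $\lambda>0$ by
\[
q(A\alpha,\alpha')=\int_Ff^*\alpha\, f^*\alpha',\qquad A\sigma=\lambda\sigma .
\]

Let $f'\colon F'\to X$ be a trianalytic surface and $f(x)=f'(x')$, with $x\neq x'$ if $F=F'$. The two tangent planes are distinct, because a totally geodesic germ is determined by its tangent space. Being quaternionic lines, they are transversal. We put
\[
y(x,x')=|u_N|^2/|u|^2\in(0,1],
\]
where $0\ne u\in T_{x'}F'$ and $u_N$ is its orthogonal projection to $N_x$. This is the squared sine of the angle between the two branches. By transversality $F\cdot F'$ is the number of such pairs $(x,x')$ if $F\ne F'$, and
\begin{equation}\label{eq:double}
F^2=k+\nu,
\end{equation}
where $\nu$ is the number of ordered pairs $x\neq x'$ with $f(x)=f(x')$.

In the next two lemmas $X$ is of one of the two known types.

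\begin{lemma}\label{lem:class}
Let $F_\Pi$ be the component of $[F]$ in $\Pi$. Then
\[
e+k=\frac{C_X\tr A}{c_X(b_2+2)},\qquad
F\cdot F'=\frac1{2c_X}\Big(\tr AA'-\frac{\tr A\,\tr A'}{b_2+2}\Big)+F_\Pi\cdot F'_\Pi .
\]
\end{lemma}
\begin{proof}
Regard the component $S\in\Sym^2\Lambda_\Q$ of $[F]$ as a self-adjoint endomorphism. The polarized Fujiki relation gives $A=c_X(\tr S+2S)$, so $\tr A=c_X(b_2+2)\tr S$. It remains to note that $c_2(X)\cdot S=C_X\tr S$ and $S\cdot F'=\tr SA'$.
\end{proof}

\begin{lemma}\label{lem:lattice}
\begin{enumerate}
\item A vector of $\Lambda^\vee$ whose square is an even integer lies in $\Lambda$. In particular, if $A^2=\lambda A$ with $\lambda\in\Z$, then $A\Lambda\subset\Lambda$.
\item Let $M\subset\Lambda$ be primitive and non-degenerate, with orthogonal projection $p_M$. Then $D_M$ is the orthogonal sum of $D'=p_M\Lambda/M$ and $D''=(\Lambda^\vee\cap M_\Q)/M$. The group $D'$ is generated by $\rk M^\perp$ elements, and $D''$ is a subgroup of $D_\Lambda$.
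\end{enumerate}
\end{lemma}
\begin{proof}
The form $D_\Lambda$ is $\Z/2\Z(-\frac12)$ or $\Z/6\Z(-\frac16)$. It has no non-zero isotropic element, and all its subgroups are non-degenerate. This gives (1), since $A\Lambda\subset\Lambda^\vee$ and $q(A\alpha)=\lambda\int_F\alpha^2$ is even. For (2), $\Lambda^\vee\cap M_\Q$ is the dual lattice of $p_M\Lambda$. So $D'$ is the orthogonal complement of the non-degenerate subgroup $D''$. Finally $D'\simeq\Lambda/(M\oplus M^\perp)$ is a quotient of $\Lambda/M$.
\end{proof}

\section{The main results}\label{section:results}\label{sec:results}

We now state our results in full. The first one contains the numerical relations on which the others depend. Except for its second item, it holds for any deformation type.

\begin{thm}\label{thm:num}
Let $F$ be a trianalytic surface in a compact irreducible hyper-K\"ahler fourfold $X$, and put $z=C_X\lambda/c_X-e-3k$.
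\begin{enumerate}
\item The endomorphism $A$ equals $\lambda$ on $P$, and it is diagonalizable with eigenvalues in $[0,\lambda]$. Moreover $z\ge0$.
\item If $X$ is of $K3^{[2]}$-type, then $k=6\lambda$.
\item If $F'\ne F$ is another trianalytic surface, then
\[
\frac{\lambda\lambda'}{c_X}=\sum_{f(x)=f'(x')}\frac1{y(x,x')}.
\]
Hence $1\le F\cdot F'\le\lambda\lambda'/c_X$, with equality on the right if and only if all intersections are orthogonal.
\item Summing over ordered pairs $x\ne x'$, we have
\[
\frac{\lambda^2}{c_X}=\frac{4k+z}{12}+\sum_{f(x)=f(x')}\frac1{y(x,x')}.
\]
\end{enumerate}
\end{thm}

The second one is the precise form of Theorem \ref{main}. Let $L_{18}$ be the orthogonal complement of $E_6^\vee(3)$ in the Leech lattice.

\begin{thm}\label{thm:class}
Let $F$ be a smooth trianalytic surface in a fourfold of $K3^{[2]}$-type or of Kummer type, and let $M=\Lambda\cap\ker A$. Then $A^2=\lambda A$, and $F$ is fixed pointwise by an automorphism $g$ as in one of the following rows. All five rows occur.
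\[
\begin{array}{c|c|c|c|c|c|c}
&X&F&\text{order of }g&\lambda&k&M\\\hline
\mathrm{(a)}&K3^{[2]}\text{-type}&K3&2&2&12&E_8(-2)\\
\mathrm{(b)}&K3^{[2]}\text{-type}&\text{torus}&3&3&18&L_{18}(-1)\\
\mathrm{(c)}&\text{Kummer type}&K3&2&2&4&0\\
\mathrm{(d)}&\text{Kummer type}&K3&3&3&6&A_2(-1)\\
\mathrm{(e)}&\text{Kummer type}&\text{torus}&2&6&36&D_4(-1)
\end{array}
\]
\end{thm}

The third one deals with singular surfaces.

\begin{thm}\label{thm:sing}
Let $F$ be a trianalytic surface in a fourfold $X$ of $K3^{[2]}$-type which is not smooth. Then $3\le\lambda\le46$ and $\rho(X)\ge14$.
\end{thm}

Since $\int_F\omega^2=\lambda q(\omega)$ and $M\subset\NS(X)$, Theorems \ref{thm:class} and \ref{thm:sing} imply Theorem \ref{main2}.

\section{The curvature identities and the proof of Theorem \ref{thm:num}}\label{sec:curv}

\subsection{Contractions and positivity}
For a vector $u$ of type $(1,0)$ put $ju=J\bar u$, and scale $\sigma$ so that $\sigma(u,ju)=|u|^2$. Put $\Omega=\sigma^2/2$ and define $\sigma^{ab}$ by $\sigma^{ab}\sigma_{ac}=\delta^b_c$. For covariant tensors with holomorphic indices we write
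\[
\langle t,t'\rangle=\sigma^{a_1b_1}\cdots\sigma^{a_mb_m}\,t_{a_1\dots a_m}\wedge t'_{b_1\dots b_m},
\]
where the coefficients may be forms of type $(0,*)$. For $2$-forms we put $\tr\eta=\langle\sigma,\eta\rangle$. Then $\tr\sigma=4$ and
\begin{equation}\label{eq:wedge}
\eta\wedge\eta'=\big(\tfrac14\tr\eta\,\tr\eta'-\tfrac12\langle\eta,\eta'\rangle\big)\,\Omega .
\end{equation}
We call a tensor $t$ \emph{$J$-real} if $\overline{J^*t}=t$. Suppose that $t$ is $J$-real with an even total number of indices. Contracting $t\otimes t$ with $\sigma$ on the holomorphic indices and with $\sbar$ on the antiholomorphic ones then gives $|t|^2$, as one sees in a unitary basis $u_1,ju_1,u_2,ju_2$. In particular, if $\phi$ is a $J$-real $(0,1)$-form on a trianalytic surface with values in tensors of odd degree, then
\begin{equation}\label{eq:pos}
\langle\phi,\phi\rangle=|\phi|^2\,\sbar .
\end{equation}

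For use in Section \ref{sec:related}, we allow $f\colon F\to X$ to be any holomorphic immersion of a compact surface on which $\sigma$ vanishes nowhere. We call this a \emph{symplectic immersion}, and we define $e,k,A,\lambda$ as before. There is a holomorphic $\sigma$-orthogonal splitting $f^*T_X=T\oplus N$ with $T=T_F$. Accordingly $\sigma=\sigma_T+\sigma_N$ and $\tr=\tr_T+\tr_N$ along $F$, and $\int_F\eta=\frac12\int_F\sigma\wedge\tr_T\eta$ for every $(2,2)$-form $\eta$.

\begin{lemma}\label{lem:trace}
Let $\eta$ be a closed $(2,2)$-form with $\int_X\eta\,\sigma\sbar=m\,q(\sigma,\sbar)$. Then
\[
\frac12\int_F\sigma\wedge\tr\eta=\frac{m\lambda}{c_X},\qquad \int_X(\tr\eta)^2\,\Omega=\frac{4m^2}{c_X}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:wedge} we have $\eta\wedge\sigma=\frac12(\tr\eta)\Omega$, so the $(0,2)$-form $\tr\eta$ is $\db$-closed. Since $\int\Omega\,\sbar^2=c_Xq(\sigma,\sbar)^2$, its class is $2m\sbar/(c_Xq(\sigma,\sbar))$. Both formulas follow.
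\end{proof}

In holomorphic coordinates the curvature of $T_X$ is $\sum_aR(\partial_a)\wedge dz^a$, where $R=\db\Gamma$ and $\Gamma$ denotes the Christoffel symbols. Put
\[
\Phi(u,v,w)=\frac1{2\pi}\sigma(R(u)v,w),\qquad H_{abcd}=\sigma^{rs}\Phi_{abr}\wedge\Phi_{cds}.
\]
Then $\Phi$ is a $\db$-closed $(0,1)$-form with values in $\Sym^3T_X^*$, which represents the Atiyah class. The $(0,2)$-form $H$ has values in $\Sym^2\Sym^2T_X^*$, and its total symmetrization is $\db$-exact \cite{Kap,HS}. Both are $J$-real, because the curvature is $J$-invariant. The Chern--Weil formula shows that the second Chern form of $X$ is the $(2,2)$-form $\kappa$ with
\[
\kappa_{ac}=\sigma^{bd}H_{abcd}.
\]
We put $\Theta=\tr\kappa=\langle\Phi,\Phi\rangle$.

The pull-back of $\Phi$ to $F$ has components $\Phi_{TTT}$, $\Phi_{TTN}$, $\Phi_{TNN}$, $\Phi_{NNN}$. We write $\Theta_{TTT}=\langle\Phi_{TTT},\Phi_{TTT}\rangle$, and similarly for the others. The first three components represent the blocks of the Atiyah class of $T\oplus N$. So $\Phi_{TTN}$ is $\db$-exact, and
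\[
e=\frac12\int_F\sigma\wedge\Theta_{TTT},\qquad k=\frac12\int_F\sigma\wedge\Theta_{TNN}.
\]
Since $f^*\Theta=\Theta_{TTT}+3\Theta_{TTN}+3\Theta_{TNN}+\Theta_{NNN}$, Lemma \ref{lem:trace} applied to $\kappa$ gives
\begin{equation}\label{eq:z}
z=\frac{C_X\lambda}{c_X}-e-3k=\frac12\int_F\sigma\wedge\Theta_{NNN}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:num} (1)]
For a trianalytic surface $T$ and $N$ are $j$-invariant. Hence the components of $\Phi$ are $J$-real, and $z\ge0$ by \eqref{eq:pos} and \eqref{eq:z}.

The map $A$ is a Hodge endomorphism for $I$, $J$ and $K$, so it equals $\lambda$ on $P$. It is diagonalizable on the negative definite space $P^\perp$. Let $\alpha$ be a harmonic form with class in $P^\perp$. It has type $(1,1)$ for all the complex structures, so it is $J$-real. Regard it as a $(0,1)$-form with values in $T_X^*$, and let $\alpha_T,\alpha_N$ be the components of its pull-back to $F$. We have $(\alpha^2)_{ab}=-2\alpha_a\wedge\alpha_b$. So \eqref{eq:pos} and Lemma \ref{lem:trace}, with $m=c_Xq(\alpha)$, give
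\begin{equation}\label{eq:A}
q(A\alpha,\alpha)=-\int_F|\alpha_T|^2\sigma\sbar,\qquad \lambda q(\alpha)=-\int_F(|\alpha_T|^2+|\alpha_N|^2)\,\sigma\sbar .
\end{equation}
Therefore the eigenvalues lie in $[0,\lambda]$.
\end{proof}

\subsection{The linear equation}
The next proposition contains Theorem \ref{thm:num} (2).

\begin{prop}\label{prop:linear}
If $X$ is of $K3^{[2]}$-type, then $k=6\lambda$ for every symplectic immersion $f\colon F\to X$.
\end{prop}
\begin{proof}
For a $2$-form $\eta$ put
\[
(\eta\odot\sigma)_{abcd}=\tfrac12(\eta_{ac}\sigma_{bd}+\eta_{ad}\sigma_{bc}+\eta_{bd}\sigma_{ac}+\eta_{bc}\sigma_{ad}).
\]
There is a parallel decomposition, orthogonal for $\langle\ ,\ \rangle$,
\[
\Sym^2\Sym^2T_X^*=\Sym^4T_X^*\oplus(\wedge^2T_X^*\odot\sigma)\oplus W,
\]
where $W$ is associated with the irreducible representation of dimension $14$ of the holonomy group $Sp(2)$. Write $H=H'+\eta\odot\sigma+w$ accordingly.

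{\bf Step 1): $\int_X\langle w,w\rangle\Omega=0$.} Contracting with $\sigma^{bd}$ gives $\kappa=3\eta+\frac12(\tr\eta)\sigma$, so $\eta=\frac13\kappa-\frac1{30}\Theta\sigma$. Hence
\[
\langle\eta\odot\sigma,\eta\odot\sigma\rangle=\langle H,\eta\odot\sigma\rangle=2\langle\kappa,\eta\rangle=\tfrac23\langle\kappa,\kappa\rangle-\tfrac1{15}\Theta^2 .
\]
On the other hand $\langle H,H\rangle=-\langle\kappa,\kappa\rangle$, as one sees by exchanging the two middle factors in the product of four copies of $\Phi$. By \eqref{eq:wedge} we have $\langle\kappa,\kappa\rangle\Omega=\frac12\Theta^2\Omega-2\kappa^2$. Thus
\[
\big(\langle H',H'\rangle+\langle w,w\rangle\big)\Omega=\Big(-\frac53\langle\kappa,\kappa\rangle+\frac1{15}\Theta^2\Big)\Omega=\frac{10}3\kappa^2-\frac{23}{30}\Theta^2\Omega .
\]
The form $H'$ is $\db$-exact, and $\int\Theta^2\Omega=3600$ by Lemma \ref{lem:trace}. So
\[
\int_X\langle w,w\rangle\Omega=\frac{10}3\cdot828-\frac{23}{30}\cdot3600=0 .
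\]

{\bf Step 2): $w$ is $\db$-exact.} Since $X$ is hyper-K\"ahler, the Weitzenb\"ock formula on $(0,2)$-forms with values in $W$ reads $2\Delta_{\db}=\nabla^*\nabla+\mathcal R$. Here $\mathcal R$ is pointwise a sum of operators $a\otimes b$, with $a,b\in\mathfrak{sp}(2)$ acting on $\wedge^{0,2}$ and on $W$ respectively. Hence $\Delta_{\db}$ commutes with $t\mapsto\overline{J^*t}$ and with the projection onto $\sbar\otimes W$, and $\mathcal R$ vanishes on $\sbar\otimes W$. It follows that the harmonic representative $w_0$ of $w$ is $J$-real. Its component along $\sbar$ is a parallel section of $W$, so it is zero. The conjugate of \eqref{eq:wedge} now gives $\langle w_0,w_0\rangle=-\frac14|w_0|^2\sbar^2$, and $w_0=0$ by Step 1.

{\bf Step 3): restriction to $F$.} Consider the holomorphic linear form on $f^*\Sym^2\Sym^2T_X^*$
\[
\ell(t)=\big(\sigma_T^{ac}\sigma_T^{bd}+\sigma_N^{ac}\sigma_N^{bd}-3\,\sigma_T^{ac}\sigma_N^{bd}\big)\,t_{abcd}.
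\]
It vanishes on symmetric tensors. On $\eta\odot\sigma$ the three contractions are $3\tr_T\eta$, $3\tr_N\eta$ and $\tr_T\eta+\tr_N\eta$, so it vanishes there too. Hence $\ell(f^*H)=\ell(f^*w)$ is $\db$-exact. By the definition of $H$,
\[
\ell(f^*H)=\Theta_{TTT}-2\Theta_{TTN}-2\Theta_{TNN}+\Theta_{NNN}.
\]
Integrating against $\sigma$ we find $e-2k+z=0$. Since $e+3k+z=30\lambda$, we obtain $k=6\lambda$.
\end{proof}

\subsection{The quadratic equation}
Let $F$ be trianalytic. Define a $\db$-closed current $\gamma$ of type $(0,2)$ on $X$ by $\gamma\wedge\Omega=\sigma\wedge[F]$. If we write the current of integration over a branch of $F$ as $\delta\,\sigma_N\wedge\sbar_N$, this branch contributes $\delta\,\sbar_N$ to $\gamma$. Pairing with $\sbar$ shows that the class of $\gamma$ in $H^2(X,\oo_X)$ is $\lambda\sbar/(c_Xq(\sigma,\sbar))$. So for every trianalytic surface $F'$, including $F$ itself,
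\begin{equation}\label{eq:global}
\int_{F'}\sigma\wedge f'^*[\gamma]=\frac{\lambda\lambda'}{c_X}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:num} (3)]
By transversality the class $f'^*[\gamma]$ is represented by the pull-back of the current $\gamma$. Let $f(x)=f'(x')$. Evaluating on a basis $u,ju$ of $T_{x'}F'$ gives $f'^*\sigma_N=y(x,x')f'^*\sigma$ at $x'$. Since $\delta\,\sigma_N\wedge\sbar_N$ pulls back to the unit mass at $x'$, the pair $(x,x')$ contributes $1/y(x,x')$ to \eqref{eq:global}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:num} (4)]
Let $\exp_x$ be the chart of K\"ahler normal coordinates at $x\in X$. It is holomorphic on a neighbourhood of $0\in T_xX$, it depends smoothly on $x$, and in any holomorphic coordinates
\begin{equation}\label{eq:exp}
\exp_x(\xi)=x+\xi-\tfrac12\Gamma_x(\xi,\xi)+O(|\xi|^3).
\end{equation}
The map $\Psi(x,\xi)=\exp_{f(x)}\xi$ is a local diffeomorphism from a small neighbourhood $\mathcal U$ of the zero section of $N$ to $X$. We give $\mathcal U$ the complex structure pulled back by $\Psi$. The current $\Psi^*\gamma$ is the sum of a current $\gamma_0$ supported on the zero section and of one current for each ordered pair $(x,x')$, supported on a transversal disc. As above, the latter contributes $1/y(x,x')$ to \eqref{eq:global}. So it suffices to prove
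\begin{equation}\label{eq:local}
\int_F\sigma\wedge[\gamma_0]|_F=\frac{4k+z}{12}.
\end{equation}

{\bf Step 1): the complex structure of $\mathcal U$.} We write $\partial,\db$ for the operators of the total space of the holomorphic bundle $N$, and $\xi$ for the tautological section. Away from the zero section put $\zeta=j\xi/|\xi|^2$, so that $\sigma(\xi,\zeta)=1$. Let $\partial_\xi,\partial_\zeta$ be the vertical vector fields of type $(1,0)$ defined by $\xi,\zeta$. Then
\[
\partial_\xi\xi=\xi,\qquad\partial_\xi\zeta=-\zeta,\qquad\partial_\zeta\xi=\zeta,\qquad\partial_\zeta\zeta=0 .
\]
Let $\Phi_i$ be the $(0,1)$-form obtained by evaluating $\Phi_{NNN}$ on $3-i$ copies of $\xi$ and $i$ copies of $\zeta$. Let $u,v$ be a local frame of $T$ with $\sigma(u,v)=1$, and identify vectors on $F$ with their horizontal lifts.

The map $\Psi$ is holomorphic on the fibres. So the vectors of type $(0,1)$ on $\mathcal U$ are the vectors $\bar s+\mu(\bar s)$, where $\mu$ is a $(0,1)$-form on $F$ with values in vector fields of type $(1,0)$, holomorphic along the fibres. Differentiating \eqref{eq:exp} gives $\mu=\frac12R(\xi)\xi+O(|\xi|^3)$, where the $T$-component is read as a horizontal vector and the $N$-component as a vertical one. Expand $\mu=\mu_1+\mu_2+\cdots$ according to the weight for scalar multiplication on $N$. Then
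\[
\mu_1=\pi(\Phi_1\partial_\xi-\Phi_0\partial_\zeta),\qquad
\mu_2=\pi\big(\Phi(v,\xi,\xi)\,u-\Phi(u,\xi,\xi)\,v\big)+(\text{a vertical term}).
\]
We identify the $(0,*)$-forms of the two complex structures by means of $\bar s\mapsto\bar s+\mu(\bar s)$. The Dolbeault operator of $\mathcal U$ becomes
\[
\db_\mu=\db+L_1+L_2+\cdots,\qquad L_i\phi=\mu_i\lrcorner\,\partial\phi,
\]
with the form part of $\mu_i$ written on the left.

Let $\mathcal A_m$ be the space of $(0,*)$-forms with values in $\oo(m)$ on the bundle of lines $\PP(N)$, regarded as forms of weight $m$ on $N\setminus F$. Such forms are $O(|\xi|^{m-1})$, and $L_i\mathcal A_m\subset\mathcal A_{m+i}$.

{\bf Step 2): a potential for $\gamma_0$.} Let $\beta=\sigma(\nabla\zeta,\zeta)\in\mathcal A_{-2}$. It vanishes on horizontal vectors and satisfies $\db\zeta=\beta\,\xi$, so $\db\beta=0$. On a fibre it is the Bochner--Martinelli form $(\bar\xi_2d\bar\xi_1-\bar\xi_1d\bar\xi_2)/|\xi|^4$, and the integral of $\beta\wedge\sigma_N$ over a sphere around the origin is $-4\pi^2$. We have
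\[
\partial_\xi\lrcorner\,\partial\beta=-2\beta,\qquad\partial_\zeta\lrcorner\,\partial\beta=0,\qquad u\lrcorner\,\partial\beta=-2\pi\Phi(u,\zeta,\zeta).
\]
The last equality holds for every horizontal $u$, because $d\beta=\sigma(\nabla^2\zeta,\zeta)-\sigma(\nabla\zeta,\nabla\zeta)$ and $\nabla_u\zeta=0$. Hence
\[
L_1\beta=-2\pi\,\Phi_1\wedge\beta=\pi\,\db\Phi_2 .
\]
So $\db_\mu(\beta-\pi\Phi_2)$ has no terms of negative weight. Its term of weight zero,
\[
\chi=L_2\beta-\pi L_1\Phi_2,
\]
is therefore $\db$-closed. For $m\ge0$ we have $H^2(\PP(N),\oo(m))=H^2(F,\Sym^mN^*)$. Thus there is $\psi_0\in\mathcal A_0$ such that $\chi+\db\psi_0$ is the pull-back of a $(0,2)$-form $\chi_0$ on $F$. Since $L_1\chi_0=0$ for reasons of degree, the term of weight one of $\db_\mu(\beta-\pi\Phi_2+\psi_0)$ is $\db$-closed as well. Adding a suitable $\psi_1\in\mathcal A_1$ turns it into a $(0,2)$-form on $F$ with coefficients linear in $\xi$.

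Put $\psi=\beta-\pi\Phi_2+\psi_0+\psi_1$. Away from $F$ we have $\db_\mu\psi=\tilde\chi$ with $\tilde\chi=\chi_0+O(|\xi|)$, so $\tilde\chi$ is continuous on $\mathcal U$. The form $\psi$ is locally integrable, and only its leading term $\beta$ contributes to the limit of the boundary integrals over small tubes around $F$. By Stokes' theorem we obtain the equation of currents
\[
\db_\mu\psi=-4\pi^2\gamma_0+\tilde\chi .
\]
Continuous forms with continuous $\db$ give a fine resolution of the structure sheaf which is compatible with restriction to submanifolds. Hence $[\gamma_0]|_F=[\chi_0]/4\pi^2$.

{\bf Step 3): the class of $\chi_0$.} Let $h$ be the Chern form of $\oo(1)$. Then $\int_F\sigma\wedge\chi_0=\int_{\PP(N)}\sigma\wedge\chi\wedge h$. The form $h$ is the sum of the Fubini--Study form of the fibres and of a horizontal $(1,1)$-form, which is killed by $\sigma$. So we may replace $\chi_0$ by the average over the fibres of the horizontal part of $\chi$. By the formulas above this part is
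\[
2\pi^2\big(\Phi(u,\xi,\xi)\wedge\Phi(v,\zeta,\zeta)-\Phi(v,\xi,\xi)\wedge\Phi(u,\zeta,\zeta)\big)+\pi^2(\Phi_0\wedge\Phi_3+\Phi_1\wedge\Phi_2).
\]
In the basis $\xi,\zeta$ the invariant tensor of $\Sym^dN\otimes\Sym^dN$ is
\[
\sum_{i=0}^d(-1)^i\binom di\,\xi^{d-i}\zeta^i\otimes\xi^i\zeta^{d-i}.
\]
If we identify it with the identity of $\Sym^dN$, its terms are projectors of rank one. By Schur's lemma, the average of each term over $SU(2)$ is $1/(d+1)$ times the sum. For $d=2$ this shows that the first bracket has average $\frac13\Theta_{TNN}$. For $d=3$ it shows that $\Phi_0\wedge\Phi_3$ and $-3\Phi_1\wedge\Phi_2$ both have average $\frac14\Theta_{NNN}$. The total average is therefore $\frac{\pi^2}6(4\Theta_{TNN}+\Theta_{NNN})$, and
\[
\int_F\sigma\wedge[\gamma_0]|_F=\frac1{24}\int_F\sigma\wedge(4\Theta_{TNN}+\Theta_{NNN})=\frac{4k+z}{12}.
\]
This is \eqref{eq:local}.
\end{proof}

\section{Fourfolds of $K3^{[2]}$-type and the proof of Theorem \ref{thm:sing}}\label{sec:K3}

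In this section $X$ is of $K3^{[2]}$-type. For a trianalytic surface $F$, Theorem \ref{thm:num} gives $k=6\lambda$, $z=12\lambda-e\ge0$ and
\begin{equation}\label{eq:K3quad}
\lambda^2-3\lambda+\frac e{12}=\sum_{f(x)=f(x')}\frac1{y(x,x')}\ \ge\ \nu .
\end{equation}
By Lemma \ref{lem:class} and \eqref{eq:double},
\begin{equation}\label{eq:K3tr}
\tr A=5\Big(\lambda+\frac e6\Big),\qquad\tr A^2=12\lambda+2\nu+\Big(\lambda+\frac e6\Big)^2 .
\end{equation}

\subsection{Smooth surfaces}
\begin{lemma}\label{lem:K3num}
If $F$ is smooth, then $A^2=\lambda A$. Either $F$ is a $K3$ surface, $\lambda=2$, $F^2=12$ and $\rk A=15$, or $F$ is a torus, $\lambda=3$, $F^2=18$ and $\rk A=5$.
\end{lemma}
\begin{proof}
The sum in \eqref{eq:K3quad} is empty. If $e=24$ we get $\lambda\in\{1,2\}$, and $z\ge0$ excludes $1$. If $e=0$ we get $\lambda=3$. By \eqref{eq:K3tr} the pair $(\tr A,\tr A^2)$ is $(30,60)$ or $(15,45)$. In both cases $\tr A(\lambda-A)=0$. As the eigenvalues lie in $[0,\lambda]$, they are all $0$ or $\lambda$.
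\end{proof}

Two smooth trianalytic surfaces with the same $A$ have the same class. Since $F^2>\lambda^2$, they coincide by Theorem \ref{thm:num} (3). So it is enough to find a fixed surface with the same $A$ as $F$. Note that the endomorphism $A$ of a surface fixed by $g$ vanishes on the coinvariant lattice of $g$.

\begin{prop}\label{prop:a}
A smooth trianalytic $K3$ surface $F\subset X$ is fixed by an involution, and $M\simeq E_8(-2)$.
\end{prop}
\begin{proof}
By Lemmas \ref{lem:K3num} and \ref{lem:lattice}, $A-1$ is an isometric involution of $\Lambda$ which is trivial on $P$. By Theorem \ref{torelli} it is induced by an involution of $X$, with anti-invariant lattice $M$. Let $F'$ be its fixed $K3$ surface. Then $A'/2$ is an orthogonal projector of rank $15$ vanishing on $M$. So $A'=A$ and $F'=F$.
\end{proof}

\begin{prop}\label{prop:b}
A smooth trianalytic torus $F\subset X$ is fixed by an automorphism of order $3$, and $M\simeq L_{18}(-1)$.
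\end{prop}
\begin{proof}
{\bf Step 1): the lattice $M$.} It is negative definite of rank $18$, and $3p_M=3-A$ preserves $\Lambda$. In the notation of Lemma \ref{lem:lattice}, $D'\simeq(\Z/3\Z)^a$ with $a\le5$. The parity statement in (L1) gives $D''=0$, so $M^\vee=p_M\Lambda$. Moreover $M$ has no vector of square $-2$. Indeed, by Theorem \ref{torelli} the reflection in such a vector would come from a symplectic involution with anti-invariant lattice of rank one.

Embed $M(-1)$ in a unimodular lattice of rank $24$ as in (L2), and let $Q$ be its orthogonal complement. It has rank $6$ and $D_Q\simeq(\Z/3\Z)^a$. So $Q^\vee(3)$ is even, and non-zero vectors of $Q^\vee$ have square at least $2/3$. Every root $r\in\Delta$ has a non-zero projection $r_Q\in Q^\vee$. Summing (L3) over an orthonormal basis of $Q_\R$ gives
\[
\tfrac12|\Delta|=\sum_{r\in\Delta}(r_Q,r_Q)\ge\tfrac23|\Delta| .
\]
Hence $\Delta$ is empty, and we have an embedding in the Leech lattice. In particular $Q$ has minimum at least $4$. The Hermite constant in dimension $6$ is $(64/3)^{1/6}$, so $\det Q\ge192$ and $a=5$. Then $Q^\vee(3)$ is even of rank $6$ and determinant $3$, so it is $E_6$ \cite{CS}. Thus $Q\simeq E_6^\vee(3)$, and $M\simeq L_{18}(-1)$ by (L4).

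{\bf Step 2): the automorphism.} Step 1 applies to the example of Namikawa and Kawatani, with an invariant K\"ahler class. There $M$ is the coinvariant lattice, and the automorphism acts trivially on $D_M$ because $M^\vee=p_M\Lambda$. Hence $L_{18}$ has an isometry of order $3$ which has no fixed vector and is trivial on the discriminant group.

We return to $F$. By (L1) and Theorem \ref{torelli}, $X$ has an automorphism $g$ of order $3$ with coinvariant lattice $M$. Its trace is $-4$ on $H^2$ and $6$ on $H^4=\Sym^2H^2$, so its fixed locus has Euler number $2-8+6=0$. This locus is not empty, since the holomorphic Lefschetz number is $3$. Its components are points, $K3$ surfaces or tori, so it contains a torus $F'$. Then $A'/3$ is an orthogonal projector of rank $5$ vanishing on $M$. So $A'=A$ and $F'=F$.
\end{proof}

\subsection{Singular surfaces}
\begin{proof}[Proof of Theorem \ref{thm:sing}]
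We have $\nu\ge2$, so $\lambda\ge3$ by \eqref{eq:K3quad}. The number $\lambda=k/6$ is rational and $2A$ preserves $\Lambda$, so $2\lambda\in\Z$. The image of $B=\lambda-A$ is a rational subspace of $P^\perp$, so $\rho(X)\ge\rk B$. Note also that $A$ has at most $b_2(F)-3$ non-zero eigenvalues on $P^\perp$.

Let $F$ be a $K3$ surface. By \eqref{eq:K3quad} and \eqref{eq:K3tr},
\[
\tr A=5\lambda+20,\qquad\tr A^2\le3\lambda^2+14\lambda+20 .
\]
The Cauchy--Schwarz inequality for the eigenvalues on $P^\perp$ gives $(2\lambda+20)^2\le19(14\lambda+20)$. Hence $\lambda<46.4$, and so $\lambda\le46$. Next, $\tr B=18\lambda-20$ and $\tr B^2\le16\lambda^2-26\lambda+20$. For $\lambda\ge3$ this gives
\[
(\tr B)^2-13\tr B^2\ge116\lambda^2-382\lambda+140>0,
\]
and therefore $\rk B\ge14$.

Let $F$ be a torus. Then $\tr A=5\lambda$ and $\tr A^2\le3\lambda^2+6\lambda$. In the same way $(2\lambda)^2\le3\cdot6\lambda$, so $\lambda\le9/2$. Finally $\rk B\ge23-6=17$.
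\end{proof}

\section{Fourfolds of Kummer type and the proof of Theorem \ref{thm:class}}\label{sec:Kum}

In this section $X$ is of Kummer type. The surfaces $Z_\tau$ are permuted transitively by $G_0$, so by \eqref{eq:Z} they have $A=2$. They give row (c). Let $F$ be any other smooth trianalytic surface, and put $n_\tau=F\cdot Z_\tau$. Theorem \ref{thm:num}, Lemma \ref{lem:class} and \eqref{eq:Z} give
\begin{gather}
k=4\lambda^2-18\lambda+e,\qquad z=18\lambda-e-3k\ge0,\qquad\tr A=\tfrac12(e+k),\label{eq:Kum1}\\
1\le n_\tau\le\tfrac23\lambda,\qquad\sum_\tau n_\tau=3(e+k).\label{eq:Kum2}
\end{gather}
Let $\bar n$ be the mean of the $n_\tau$, so that $F_\Pi\cdot Z_\tau=n_\tau-\bar n$. By \eqref{eq:Z}, for any two such surfaces, equal or not,
\begin{equation}\label{eq:Kum3}
F\cdot F'=\frac16\Big(\tr AA'-\frac{\tr A\,\tr A'}9\Big)+\frac13\sum_\tau(n_\tau-\bar n)(n'_\tau-\bar n').
\end{equation}

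\subsection{$K3$ surfaces}
\begin{prop}\label{prop:d}
If $F$ is a $K3$ surface, then it is as in row {\rm(d)} of Theorem \ref{thm:class}.
\end{prop}
\begin{proof}
{\bf Step 1): the endomorphism $A$.} By \eqref{eq:Kum1}, $z=-12(\lambda-2)(\lambda-4)$, so $2\le\lambda\le4$. By \eqref{eq:Kum2}, $n_\tau\in\{1,2\}$, and the value $2$ is taken $3k-9$ times. Since $F^2=k$, formula \eqref{eq:Kum3} becomes
\begin{equation}\label{eq:Kum4}
\tr A^2=6k+\frac{(24+k)^2}{36}-\frac{2(k-3)(30-k)}9=36+\frac{k^2}4 .
\end{equation}
Suppose that $\lambda$ is irrational. Its conjugate $\frac92-\lambda$ is an eigenvalue of $A$ with the same multiplicity, which must be $3$. The remaining eigenvalue is $(k-3)/2$. This gives $\tr A^2=27+k^2/4$, contradicting \eqref{eq:Kum4}.

So $\lambda$ is rational, and $4k-15=(4\lambda-9)^2$ shows that $4\lambda-9$ is an odd integer. The possibilities are
\[
\begin{array}{c|ccccc}
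\lambda&2&5/2&3&7/2&4\\\hline
k&4&4&6&10&16\\
\tr A^2&40&40&45&61&100\\
\lambda\tr A&28&35&45&119/2&80
\end{array}
\]
Since $\tr A^2\le\lambda\tr A$, we obtain $\lambda=3$, $k=6$, $A^2=3A$ and $\rk A=5$.

{\bf Step 2): the automorphism.} The lattice $M$ is negative definite of rank $2$. By Lemma \ref{lem:lattice} and (L1), $D_M$ is killed by $3$, so $M\simeq A_2(-1)$. Its rotation of order $3$ is trivial on $D_M$, so it is induced by an automorphism. The automorphisms which induce a power of this rotation form a group of order $486$. Let $G$ be a Sylow $3$-subgroup, of order $3^5$.

Let $F_1,\dots,F_m$ be the $G$-orbit of $F$. These surfaces have the same $A$, so the first term in \eqref{eq:Kum3} is $10/3$ for every pair. The second term is a positive semi-definite form. By Theorem \ref{thm:num} (3), $F_i\cdot F_j\le3$ for $i\ne j$. Hence
\[
\tfrac{10}3m^2\le(F_1+\dots+F_m)^2\le6m+3m(m-1),
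\]
i.e.~$m\le9$. So the stabilizer of $F$ in $G$ has order at least $27$. A finite group of symplectic automorphisms of a $K3$ surface embeds in the Mathieu group $M_{23}$ \cite{Mu}, whose order is not divisible by $27$. Therefore some element of order $3$ acts trivially on $F$.
\end{proof}

\subsection{Tori}
We first construct the involutions which will fix the tori.

\begin{lemma}\label{lem:Q8}
Suppose that $\Lambda\cap P^\perp\simeq D_4(-1)$, and let $\tau\in\mathbb A$. There is a group $G$ of automorphisms, with $\iota_\tau$ in its centre, such that $G/\langle\iota_\tau\rangle$ is the quaternion group $Q_8$. The two elements $\epsilon$ and $\epsilon\iota_\tau$ over $-1\in Q_8$ are involutions acting as $-1$ on $P^\perp$, and each of them fixes a surface.
\end{lemma}
\begin{proof}
Left multiplication on the quaternions embeds $Q_8$ in the Weyl group of $D_4$, with determinant $1$. By (L1) and Theorem \ref{torelli}, its elements are induced by automorphisms. After composing with elements of $G_0$ we may assume that these commute with $\iota_\tau$, and then they are unique up to $\iota_\tau$. This defines $G$.

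Let $a,b\in G$ lift the standard generators of $Q_8$, and put $\epsilon=[a,b]$. The elements $a^2$, $b^2$ and $\epsilon$ agree up to $\iota_\tau$, so they commute with $a$ and $b$. Thus $\epsilon^2=[a^2,b]=1$.

Suppose that $\epsilon$ or $\epsilon\iota_\tau$ has only isolated fixed points. By the holomorphic Lefschetz formula for $\oo_X$ there are $48$ of them. The same formula then gives $-12$ for the Lefschetz number of the cotangent bundle. But the trace is $-3$ on $H^{1,1}$ and on $H^{1,3}=\sbar H^{1,1}$, and $h^{1,2}=4$. So this Lefschetz number is at least $2$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:minus}
Let $\epsilon$ be an involution which preserves a smooth trianalytic torus $F$ and fixes a surface $F'\ne F$. Then the linear part of $\epsilon|_F$ is $-1$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:num} (3) there is a point $x\in F\cap F'$. The plane $T_xF$ is invariant and complementary to the $(+1)$-eigenspace $T_xF'$, so it is the $(-1)$-eigenspace.
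\end{proof}

\begin{prop}\label{prop:e}
If $F$ is a torus, then it is as in row {\rm(e)} of Theorem \ref{thm:class}.
\end{prop}
\begin{proof}
{\bf Step 1): the class of $F$.} By \eqref{eq:Kum1} we have $k\le6\lambda$ and $k=2\tr A\ge6\lambda$. Hence $\lambda=6$, $k=36$, and $A=6p$, where $p$ is the orthogonal projection onto $P$. Now \eqref{eq:Kum2} and \eqref{eq:Kum3} give
\[
1\le n_\tau\le4,\qquad\sum n_\tau=108,\qquad\sum n_\tau^2=216 .
\]
So $\sum(n_\tau-1)(4-n_\tau)=0$. Thus $n_\tau=4$ on a set $\Sigma(F)\subset\mathbb A$ of nine elements, and $n_\tau=1$ elsewhere. If $F'$ is another smooth trianalytic torus, \eqref{eq:Kum3} and Theorem \ref{thm:num} (3) give
\begin{equation}\label{eq:tori}
F\cdot F'=9+3\,|\Sigma(F)\cap\Sigma(F')|\le12 .
\end{equation}

{\bf Step 2): $\Sigma(F)$ is an affine plane.} Let $\tau\neq\tau'$ be in $\Sigma(F)$, and let $\tau''$ be the third point of their line. The involution $\iota_{\tau''}$ exchanges $\tau$ and $\tau'$, so it preserves $F$ by \eqref{eq:tori}. It therefore preserves $\Sigma(F)$, which has odd cardinality and so contains $\tau''$. Hence $\Sigma(F)$ is an affine plane, and $\iota_\tau$ preserves $F$ for every $\tau\in\Sigma(F)$. By Lemma \ref{lem:minus} these involutions have linear part $-1$ on $F$. So their products in pairs form a subgroup $G_1\simeq(\Z/3\Z)^2$ of $G_0$ which acts on $F$ by translations. This action is faithful.

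{\bf Step 3): $M\simeq D_4(-1)$.} Write $F=V/L$, and let $\alpha$ be a harmonic form on $X$ with integral class. By \eqref{eq:A} its component in $P^\perp$ restricts to zero on $F$. So $\alpha|_F$ is constant, i.e.~an integral alternating form on $L$. As $X$ is simply connected, there is a unique Hermitian line bundle with connection whose Chern form is $\alpha$, and so it is preserved by $G_1$. Let $t\in V$ represent an element of $G_1$. Comparing the holonomy along a closed geodesic of $F$ with the holonomy along its translate by $t$, we find $\alpha(t,L)\subset\Z$. Thus modulo $3$ all the forms $\alpha|_F$ factor through the same $2$-dimensional quotient of $L/3L$. It follows that
\[
6\,q(p\alpha,\alpha')=\int_F\alpha\,\alpha'\in3\Z\qquad\text{for all }\alpha,\alpha'\in\Lambda .
\]
Hence $2p\Lambda\subset\Lambda^\vee$, and $q(p\alpha)\in\Z$ because $\int_F\alpha^2$ is even. By Lemma \ref{lem:lattice} (1), $2p\Lambda\subset\Lambda$.

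The lattice $M=\Lambda\cap P^\perp$ has rank $4$. In Lemma \ref{lem:lattice} (2), the group $D'$ is killed by $2$, is generated by three elements, and has an integer-valued quadratic form. So it is $0$ or $(\Z/2\Z)^2$, and its signature is divisible by $4$. By (L1), $D''$ has odd order. A form on $\Z/3\Z$ has signature $\pm2$ modulo $8$, so $D''=0$ and $D'\ne0$. Thus $M(-1)$ is even of rank $4$ and determinant $4$, i.e.~it is $D_4$.

{\bf Step 4): the involution.} Fix $\tau\in\Sigma(F)$, and let $\mathcal T$ be the set of smooth trianalytic tori $F'$ with $\tau\in\Sigma(F')$. On each of them $\iota_\tau$ has $16$ fixed points. Exactly $4$ lie on $Z_\tau$, and the other $12$ are among the $36$ isolated fixed points of $\iota_\tau$. For two members of $\mathcal T$ equality holds in \eqref{eq:tori}, so they are orthogonal wherever they meet. Hence at most two of them pass through any point, and $|\mathcal T|\le6$.

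The group $G$ of Lemma \ref{lem:Q8} acts on $\mathcal T$ through $Q_8$. All stabilizers in $Q_8$ are non-trivial, so they contain $-1$. Therefore $\epsilon$ and $\epsilon\iota_\tau$ preserve $F$. If neither fixed $F$ pointwise, both would have linear part $-1$ by Lemma \ref{lem:minus}. Their product $\iota_\tau$ would then have linear part $1$, contradicting Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
By Propositions \ref{prop:a}, \ref{prop:b}, \ref{prop:d} and \ref{prop:e}, it remains to show that all rows occur. Examples for (a), (b) and (c) are recalled in Section \ref{subsec:X}.

For (d), take an abelian surface $S$ with a symplectic group automorphism $g$ of order $3$. On the generalized Kummer fourfold of $S$, it fixes the closure of the set of triples $\{x,gx,g^2x\}$, which is a $K3$ surface birational to $S/g$. Here $M\ne0$, since $g$ acts non-trivially on $\Lambda$.

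For (e), regard $U^{\oplus4}$ as an overlattice of $D_4\oplus D_4(-1)$, and choose $v\in D_4$ of square $6$. Then $v^\perp\simeq\Lambda$ contains $M=D_4(-1)$ primitively. The form on $D_M\simeq(\Z/2\Z)^2$ is integer-valued, so $D''=0$. Hence the primitive vectors of $M$ have divisibility $1$ in $\Lambda$. By surjectivity of the period map there is $X$ with $\NS(X)=M$. The walls of the K\"ahler cone are defined by classes of divisibility $2$, $3$ or $6$ \cite[Section 1.2]{MTW}, so the K\"ahler cone of $X$ is the positive cone. We can thus choose the metric with $P=M^\perp_\R$. Lemma \ref{lem:Q8} gives a fixed surface whose $A$ vanishes on $M$, and it must belong to row (e).
\end{proof}

\begin{rem}
The involutions of row (e) act non-trivially on $H^2(X,\Z)$ and exist only on non-projective fourfolds. They are not of the form described in \cite[Theorem 7.5]{KM}. We have used that result only for the involutions $\iota_\tau$.
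\end{rem}

\section{Related topics}\label{sec:related}

\subsection{Which $K3$ surfaces occur}
Camere, Garbagnati, G.~Kapustka and M.~Kapustka proved that a $K3$ surface is the fixed surface of a symplectic involution on a fourfold of $K3^{[2]}$-type exactly when $E_7(-2)$ embeds primitively in its N\'eron--Severi lattice \cite[Theorem 1.1]{CGKK}. Together with Proposition \ref{prop:a}, this gives a statement in which no automorphism appears.

\begin{cor}
A $K3$ surface $F$ is isomorphic to a hyper-K\"ahler submanifold of some fourfold of $K3^{[2]}$-type if and only if $E_7(-2)$ embeds primitively in $\NS(F)$.
\end{cor}

\subsection{Submanifolds of non-projective fourfolds}
Proposition \ref{prop:linear} does not require $F$ to be trianalytic. This allows us to determine all the complex submanifolds of certain fourfolds.

\begin{cor}
Let $X$ be a fourfold of $K3^{[2]}$-type such that $\NS(X)$ is orthogonal to a K\"ahler class $\omega$. Then every connected compact complex submanifold of $X$, other than a point or $X$, is a surface fixed by a symplectic automorphism of order $2$ or $3$.
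\end{cor}
\begin{proof}
A curve or a divisor would have volume zero with respect to $\omega$. So the submanifold is a K\"ahler surface $F$ without curves, i.e.~a $K3$ surface or a torus. If the complex span of a rational subspace of $\Lambda_\Q$ contains $\sigma$, then it contains $\NS(X)^\perp$, and hence $\omega$. Applying this to the kernel of the restriction to $F$, we see that $\sigma|_F\ne0$. Thus $\sigma|_F$ vanishes nowhere, and $\lambda=k/6$ is rational by Proposition \ref{prop:linear}. Applying the same observation to $\ker(A-\lambda)$, we get $A\omega=\lambda\omega$. For the hyper-K\"ahler metric with $\omega_I=\omega$ this gives
\[
\int_F\omega_I^2=\int_F\omega_J^2=\int_F\omega_K^2 .
\]
By the equality case of Wirtinger's inequality $F$ is trianalytic, as in \cite{V1}, and Theorem \ref{main} applies.
\end{proof}

\end{document}
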